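\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\sP}{\mathsf P}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\lmmse}{\operatorname{lmmse}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Kolmogorov--Szeg\H{o} Formula\\ for Every Ergodic Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kolmogorov--Szeg\H{o} formula for the entropy rate of a Gaussian process is extended, as an identity, to every stationary ergodic process of finite variance. The power spectrum is replaced by the spectrum of the error in predicting each frequency, nonlinearly, from the lower ones. This error is shown to be exactly Gaussian, whatever the law of the process. As a consequence, the entropy power of every such process is its limiting prediction error after one explicit family of all-pass filters. Further consequences are a frequency-by-frequency entropy power inequality, a spectral formula for the mutual information rate, and a description of the ergodic processes that nearly maximize the Shannon or R\'enyi rate in Burg's problem.
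\end{abstract}

\section{Introduction}

Burg's theorem \cite{Burg}, \cite[Theorem~12.6.1]{CT} identifies the largest Shannon entropy rate that is compatible with finitely many autocovariances. Bunte and Lapidoth \cite{BL} showed that the same number is the supremum of the R\'enyi rate of every order above one. Both upper bounds come from comparison with a Gaussian process, whose entropy rate is given by the Kolmogorov--Szeg\H{o} integral of its power spectrum. For other processes this integral is only an upper bound, and the gap can be infinite.

Here we close the gap. To every stationary ergodic process of finite variance we attach a function of frequency, its \emph{innovation spectrum}, whose Kolmogorov--Szeg\H{o} integral equals the entropy rate. No mixing, density, or higher-moment assumption is needed. The reason is structural: when the process is revealed in order of increasing frequency, rather than increasing time, its innovations are always Gaussian.

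We first fix notation. The probability space has a countably generated $\sigma$-field and carries an invertible, ergodic, measure-preserving map $T$. A \emph{process} is a real sequence of the form $V_n=V_0\circ T^n$, $n\in\mathbb Z$. Thus all processes are jointly stationary and ergodic. They are square-integrable unless stated otherwise. Logarithms are natural, and $\|\cdot\|$ is the $L^2$ norm.

Let $Uf=f\circ T$, and let $U=\int_{(-\pi,\pi]}e^{i\omega}\,\Pi(\dd\omega)$ be the spectral resolution of this unitary operator. Operators that commute with $U$ act on processes termwise. For example, $g(U)V$ is the output of the filter with frequency response $g$. For a Borel set $B\subseteq[0,\pi]$ put
\[
\Pi_B=\Pi\bigl(B\cup(-B)\bigr),\qquad V^B=\Pi_BV,\qquad \sigma_V(B)=\|V_0^B\|^2 .
\]
So $V^B$ is the part of $V$ in the band $B$, and $\sigma_V$ is the spectral measure. The \emph{spectral density} $S_V$ is the density of the absolutely continuous part of $\sigma_V$ with respect to the uniform probability measure $m$ on $[0,\pi]$.

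The differential entropy of a square-integrable vector lies in $[-\infty,\infty)$; it is $-\infty$ if there is no density. The entropy rate and the entropy power of $V$ are
\begin{equation}\label{eq:rate}
h(V)=\lim_{n\to\infty}\frac1n h(V_1^n)=\inf_n\frac1n h(V_1^n),\qquad N(V)=\frac{e^{2h(V)}}{2\pi e},
\end{equation}
where $V_1^n=(V_1,\dots,V_n)$. The rate $h(V|Y)$ is defined in the same way, with conditioning on the entire process $Y$. Let $\mmse(V)$ be the least mean-square error in predicting $V_0$ from $V_{-1},V_{-2},\dots$, and let $\lmmse(V)$ be the least error of linear predictors. The classical formulas of Szeg\H{o} and Kolmogorov \cite{GS,Pinsker} are
\begin{align}
\lmmse(V)&=\exp\int\log S_V\dd m &&\text{for every }V,\label{eq:KS1}\\
h(V)&=\frac12\int\log(2\pi e\,S_V)\dd m &&\text{for Gaussian }V.\label{eq:KS2}
\end{align}

The idea that ergodicity can force Gaussianity through the spectral process goes back to Foia\c{s} and Str\u{a}til\u{a} \cite{FS}, who treated continuous spectra on Kronecker sets; see also Parreau \cite{Parreau}. In that setting disjoint bands are independent. Our Theorem~\ref{thm:gauss} is a martingale counterpart that holds for every spectrum. It also resembles the innovations theorem of nonlinear filtering \cite{FKK}, which, however, starts from observations in Gaussian noise. Central limit theorems for Fourier transforms at a single frequency are proved in \cite{PeligradWu,Bjorklund}. For IID signals and IID Gaussian measurement matrices, Reeves and Pfister \cite{RP} express the information in each new measurement through a conditional variance. This is the closest precedent for Theorem~\ref{thm:formula} that we know. Entropy lower bounds on nonlinear prediction are due to Kanter \cite{Kanter} and to Shepp, Slepian, and Wyner \cite{SSW}.

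\section{Main Results}

Theorems~\ref{thm:gauss} and~\ref{thm:formula} are proved in Section~\ref{sec:main}, Theorem~\ref{thm:chirp} in Section~\ref{sec:chirp}, and their consequences in Section~\ref{sec:cons}.

\subsection{The Innovation Spectrum and the Entropy Rate}

Let $X$ be a process. We allow for a side-information process $Y$, which need not be square-integrable and may be constant. For $a\in[0,\pi]$ let $\F_a$ be the $\sigma$-field generated by the two processes $X^{[0,a]}$ and $Y$, and write $\E_a=\E[\,\cdot\,|\F_a]$. These $\sigma$-fields increase with $a$ and are $T$-invariant. Hence the projections $\E_a$ commute with one another, with $U$, and with $\Pi(\cdot)$.

Let $S_a$ be the spectral density of the estimation error $X-\E_aX$. Since $\|\Pi_B(I-\E_a)X_0\|$ is nonincreasing in $a$ for every $B$, we have $S_b\le S_a\le S_X$ almost everywhere (a.e.) when $a<b$. The \emph{innovation spectrum} of $X$ given $Y$ is
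\begin{equation}\label{eq:M}
M_{X|Y}(\omega)=\inf\{S_a(\omega)\colon a\in\mathcal D,\ a<\omega\},
\end{equation}
where $\mathcal D$ is a countable dense subset of $[0,\pi]$. By monotonicity, the choice of $\mathcal D$ matters only on a null set. When $Y$ is constant we write $M_X$. Thus $M_X(\omega)$ is the power density at $\omega$ that cannot be predicted from lower frequencies, and
\[
0\le M_{X|Y}\le M_X\le S_X\qquad\text{a.e.}
\]
If $X$ is Gaussian then disjoint bands are independent, and $M_X=S_X$.

We next construct a process with this spectrum. A partition $\cP$ with points $0=\omega_0<\dots<\omega_K=\pi$ has cells $B_1=[0,\omega_1]$ and $B_k=(\omega_{k-1},\omega_k]$ for $k\ge2$. Put
\begin{equation}\label{eq:Q}
Q_\cP=\sum_{k=1}^K\Pi_{B_k}\bigl(I-\E_{\omega_{k-1}}\bigr).
\end{equation}
In $Q_\cP X$ each band is replaced by the error in predicting it from the bands below. Let $\Lambda$ be the set of atoms of $\sigma_X$, and let $X^{\mathrm c}=X-X^\Lambda$ be $X$ with its spectral lines removed.

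\begin{proposition}\label{prop:G}
As the mesh of $\cP$ tends to zero, $Q_\cP X^{\mathrm c}$ converges in $L^2$ to a process $G$ with the following properties.
\begin{enumerate}
\item The measure $\sigma_G$ has no atoms, and $S_G=M_{X|Y}$ a.e.
\item For every $a$, the process $G^{[0,a]}$ is $\F_a$-measurable, and $\E_aG^{(a,\pi]}=0$.
\item For every Borel set $B$, $\sigma_X=\sigma_{G^B}+\sigma_{X-G^B}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $Q_\cP$ are orthogonal projections that commute with $U$ and decrease under refinement. As a net they therefore converge strongly to a projection $Q$. Put $G=QX^{\mathrm c}$.

Fix a partition $\cP_0$ with $K$ cells. The projection $Q_\cP$ agrees with that of the common refinement of $\cP$ and $\cP_0$, except on at most $K$ cells of $\cP$. The $\sigma_{X^{\mathrm c}}$-measure of these cells tends to zero with the mesh of $\cP$. Hence $\varlimsup\|Q_\cP X_0^{\mathrm c}\|\le\|Q_{\cP_0}X_0^{\mathrm c}\|$. As $\cP_0$ is arbitrary,
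\[
\|Q_\cP X_0^{\mathrm c}-G_0\|^2=\|Q_\cP X_0^{\mathrm c}\|^2-\|G_0\|^2\longrightarrow0 .
\]

Convergence in $L^2$ implies convergence of the spectral measures in total variation, and thus of the spectral densities in $L^1(m)$. The spectral density of $Q_\cP X^{\mathrm c}$ is $S_{\omega_{k-1}}$ on $B_k$. Along nested partitions with vanishing mesh it decreases to $M_{X|Y}$. Since also $\sigma_G\le\sigma_{X^{\mathrm c}}$, Part~1 follows. Part~2 holds for $Q_\cP X^{\mathrm c}$ whenever $a$ is a point of $\cP$, and it passes to the limit. Part~3 holds because $G^B$ is the image of $X$ under an orthogonal projection that commutes with $U$.
\end{proof}

We call $G$ the \emph{spectral innovation} of $X$ given $Y$.

\begin{theorem}[Spectral Innovations Are Gaussian]\label{thm:gauss}
The process $G$ is centered and Gaussian. For every $a$, the process $G^{(a,\pi]}$ is independent of $\F_a$.
\end{theorem}

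This Gaussian process accounts for all the entropy of $X$:

\begin{theorem}[Entropy Rate of an Ergodic Process]\label{thm:formula}
For every stationary ergodic process $X$ of finite variance,
\begin{equation}\label{eq:formula}
h(X)=\frac12\int\log(2\pi e\,M_X)\dd m ,
\end{equation}
where both sides may be $-\infty$. More generally,
\begin{equation}\label{eq:formulaY}
h(X|Y)=\frac12\int\log(2\pi e\,M_{X|Y})\dd m .
\end{equation}
\end{theorem}

\subsection{Entropy Power as a Prediction Error}

An all-pass filter leaves the spectrum, and hence the linear prediction error, unchanged. It can, however, change the nonlinear prediction error. Consider the chirp filters
\begin{equation}\label{eq:chirp}
H_\tau(\omega)=e^{-i\tau\omega|\omega|/2}\quad(|\omega|<\pi),\qquad H_\tau(\pi)=1 .
\end{equation}

\begin{theorem}[Operational Meaning of Entropy Power]\label{thm:chirp}
For every stationary ergodic process $X$ of finite variance,
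\begin{equation}\label{eq:pred}
N(X)=\inf_H\mmse\bigl(H(U)X\bigr)=\lim_{\tau\to\infty}\mmse\bigl(H_\tau(U)X\bigr),
\end{equation}
where the infimum is over all real filters with $|H|\equiv1$.

Suppose further that $N(X)>0$. Let $V=H_\tau(U)X$, let $\mu_\tau$ be the conditional law of $V_0$ given $V_{-1},V_{-2},\dots$, and let $\hat V_0$ be its mean. Then
\begin{equation}\label{eq:condgauss}
\lim_{\tau\to\infty}\E\Bigl[D\bigl(\mu_\tau\,\big\|\,\mathcal N(\hat V_0,N(X))\bigr)\Bigr]=0 .
\end{equation}
\end{theorem}

The filters $H_\tau$ do not depend on $X$.

\subsection{Filters, Sums, and Burg's Problem}

The innovation spectrum transforms like a power spectrum under filtering, and it is superadditive.

\begin{proposition}\label{prop:calc}\mbox{}
\begin{enumerate}
\item Let $g$ be the response of a real filter, with $g\in L^2(\sigma_X)$ and $g\ne0$ $\sigma_X$-a.e. Then $M_{g(U)X}=|g|^2M_X$ a.e.
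\item If $X$ and $X'$ are independent (and jointly ergodic), then
\begin{equation}\label{eq:super}
M_{X+X'}\ge M_X+M_{X'}\qquad\text{a.e.}
\end{equation}
\end{enumerate}
\end{proposition}

By Theorem~\ref{thm:formula}, $N(X)$ is the geometric mean of $M_X$. Part~1 therefore gives Shannon's formula $h(g(U)X)=h(X)+\int\log|g|\dd m$ \cite{Shannon} whenever $\log|g|$ is also integrable. Geometric means are superadditive, so \eqref{eq:super} gives the entropy power inequality $N(X+X')\ge N(X)+N(X')$ \cite{Shannon,Stam}. That inequality is not used in our proofs.

Three standard Gaussian formulas now carry over, one as an identity and two as bounds. Let $R_X(D)=\lim_n n^{-1}\inf I(X_1^n;\hat X_1^n)$, the infimum being subject to $\E|X_1^n-\hat X_1^n|^2\le nD$.

\begin{corollary}\label{cor:water}\mbox{}
\begin{enumerate}
\item If $h(X)>-\infty$, then
\[
\lim_{n\to\infty}\frac1nI(X_1^n;Y)=\frac12\int\log\frac{M_X}{M_{X|Y}}\dd m ,
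\]
and the integrand is nonnegative.
\item If $h(X)>-\infty$, and if $\Gamma$ is an independent Gaussian process with spectral measure $\Phi\dd m$, then
\[
\lim_{n\to\infty}\frac1nI(\Gamma_1^n;\Gamma_1^n+X_1^n)\ge\frac12\int\log\Bigl(1+\frac{\Phi}{M_X}\Bigr)\dd m .
\]
\item For every $\theta>0$,
\[
R_X\Bigl(\int\min\{M_X,\theta\}\dd m\Bigr)\ge\frac12\int\log^+\frac{M_X}{\theta}\dd m .
\]
In particular, $M_X=0$ a.e.\ if $X$ takes finitely many values.
\end{enumerate}
\end{corollary}

Part~1 extends the Gaussian coherence formula \cite{Pinsker}. Part~3 sharpens the Shannon lower bound, and it can be nontrivial even when $h(X)=-\infty$.

Finally we return to Burg's constraints
\begin{equation}\label{eq:burg}
\E[X_0X_k]=\gamma_k,\qquad k=0,\dots,p,
\end{equation}
where the matrix $(\gamma_{|j-k|})_{j,k=0}^p$ is positive definite. Let $S^\star$ and $h^\star$ be the spectral density and the entropy rate of the $p$-th order Gauss--Markov process that satisfies them. Let $h_\alpha$ denote the R\'enyi rate of order $\alpha$, as in \cite{BL}.

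\begin{corollary}[Exact Deficit in Burg's Theorem]\label{cor:burg}
If $X$ satisfies \eqref{eq:burg}, then $X=\tilde G+A$, where $\tilde G$ is a Gaussian process that is a function of $X$ and has spectral measure $M_X\dd m$, and
\begin{equation}\label{eq:deficit}
2\bigl(h^\star-h(X)\bigr)=\int\Bigl(\frac{M_X}{S^\star}-1-\log\frac{M_X}{S^\star}\Bigr)\dd m+\int\frac{\dd\sigma_A}{S^\star}.
\end{equation}
Consequently, if $h(X)\ge h^\star-\eps$, or if $h_\alpha(X)\ge h^\star-\eps$ for some $\alpha>1$, then the first integral is at most $2\eps$, and $\E[A_0^2]\le2\eps\max S^\star$.
\end{corollary}

\section{Preliminaries}

\subsection{Gaussian Smoothing}

Part~1 of the next lemma is a form of the Wasserstein continuity of entropy of Polyanskiy and Wu \cite{PW}.

\begin{lemma}\label{lem:smooth}
Let $\bv A,\bv B$ be square-integrable vectors in a $d$-dimensional Euclidean space, and let $\F$ be a $\sigma$-field. Let $\bv W$ be a standard Gaussian vector that is independent of $(\bv A,\bv B,\F)$.
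\begin{enumerate}
\item If $\E|\bv A-\bv B|^2\le\Delta$ and $\eps>0$, then
\[
\bigl|h(\bv A+\eps\bv W|\F)-h(\bv B+\eps\bv W|\F)\bigr|\le\frac{\sqrt{d\Delta}}{\eps}+\frac{\Delta}{2\eps^2}.
\]
\item As $\eps\downarrow0$, $h(\bv A+\eps\bv W|\F)$ decreases to $h(\bv A|\F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat trivial $\F$. The general case follows by averaging over the conditional laws, using Jensen's inequality in Part~1 and monotone convergence in Part~2.

Let $q$ be the density of $\bv B+\eps\bv W$. The function $q(y)e^{|y|^2/(2\eps^2)}$ is log-convex, so
\[
-\log q(y+v)\le-\log q(y)-\langle\nabla\log q(y),v\rangle+\frac{|v|^2}{2\eps^2}.
\]
Substitute $y=\bv B+\eps\bv W$ and $v=\bv A-\bv B$, and take expectations. The left side is then at least $h(\bv A+\eps\bv W)$. Moreover, $-\nabla\log q(y)=\E[\bv W|y]/\eps$ has second moment at most $d/\eps^2$. The Cauchy--Schwarz inequality and symmetry give Part~1.

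Adding independent noise cannot reduce entropy, so the limit in Part~2 is monotone and is at least $h(\bv A)$. The reverse inequality follows from
\[
h(\bv A)=\frac d2\log2\pi+\frac12\E|\bv A|^2-D(\bv A\|\bv W)
\]
and the weak lower semicontinuity of relative entropy.
\end{proof}

\subsection{Bands of a Finite Block}

For a process $V$ write $\bv V=(V_1,\dots,V_n)$. For $B\subseteq[0,\pi]$, let $\sP_B$ be the orthogonal projection of $\mathbb R^n$ that retains the discrete Fourier frequencies $2\pi j/n$ lying in $B\cup(-B)$ modulo $2\pi$. If $B$ is an interval, its rank is $n\,m(B)+O(1)$.

\begin{lemma}\label{lem:dft}
Let $B$ be an interval none of whose endpoints in $(0,\pi)$ is an atom of $\sigma_V$. Then $\E|\sP_B\bv V-\bv V^B|^2=o(n)$.
\end{lemma}

\begin{proof}
Define the measure $\sigma_V^{(n)}(C)=n^{-1}\E|\sP_C\bv V|^2$. With $\mathsf C$ denoting the cyclic shift,
\[
\int\cos(j\omega)\dd\sigma_V^{(n)}=\frac1n\E\langle\bv V,\mathsf C^j\bv V\rangle\longrightarrow\E[V_0V_j]=\int\cos(j\omega)\dd\sigma_V .
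\]
So $\sigma_V^{(n)}\to\sigma_V$ weakly. Apply this to the processes $V^B$ and $V-V^B$. Both terms on the right of
\[
\sP_B\bv V-\bv V^B=\sP_B(\bv V-\bv V^B)-(I-\sP_B)\bv V^B
\]
are then seen to have second moment $o(n)$.
\end{proof}

\subsection{The Past of a Chirp-Filtered Process}

The filter $H_\tau$ delays the frequency $\omega$ by $\tau\omega$, so low frequencies arrive first. The following lemma makes this precise. Its proof is in Appendix~\ref{app:chirp}.

\begin{lemma}\label{lem:chirp}
Let $X$ be centered, let $Y$ be constant, and let $0<a<b<b'<\pi$. Let $D$ be an $\F_a$-measurable process with $\sigma_D$ carried by $[b,b']$. Put $V=H_\tau(U)X$. Then, for each fixed $j$, the $L^2$ distance from $H_\tau(U)D_j$ to the space of square-integrable functions of $V_{-1},V_{-2},\dots$ tends to zero as $\tau\to\infty$.
\end{lemma}

\section{Proofs of Theorems~\ref{thm:gauss} and~\ref{thm:formula}}\label{sec:main}

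\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
For $b\in[0,\pi]$ define the complex random variable $Z(b)=\Pi((0,b])G_0$, and let $\nu=\sigma_G/2$. By Proposition~\ref{prop:G}, $\nu$ has no atoms, and $Z$ is an $(\F_b)$-martingale with
\[
\E|Z(b)-Z(a)|^2=\nu((a,b]).
\]
Being continuous in $L^2$, it remains a martingale for the completed, right-continuous filtration. We take a version with right-continuous paths that have left limits.

We shall show that the quadratic variations $[Z,\bar Z]$ and $[Z,Z]$ are deterministic. Recall the following facts \cite[Section~II.6]{Protter}. Over any interval, their increments are the limits in probability of $\sum_k|\Delta_k|^2$ and $\sum_k\Delta_k^2$, where the $\Delta_k$ are the increments of $Z$ along partitions with vanishing mesh. The jumps of $[Z,\bar Z]$ are the squared moduli of the jumps of $Z$. Finally, $\E[Z,\bar Z]_b=\nu((0,b])$.

If $\Delta$ is the increment of $Z$ over a subinterval of $(a,b]$, then the spectral theorem gives $\|U\Delta-e^{ib}\Delta\|\le(b-a)\|\Delta\|$. Since $U$ is composition with $T$, it is multiplicative. Therefore
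\begin{equation}\label{eq:almost}
\E\bigl||\Delta|^2\circ T-|\Delta|^2\bigr|\le\E\bigl|\Delta^2\circ T-e^{2ib}\Delta^2\bigr|\le2(b-a)\|\Delta\|^2 .
\end{equation}

We first treat $[Z,\bar Z]$. Apply \eqref{eq:almost} to each cell of a partition of $(0,b]$, sum over the cells, and let the mesh tend to zero. This shows that $[Z,\bar Z]_b$ is $T$-invariant. By ergodicity it equals its mean. By right-continuity, almost surely
\begin{equation}\label{eq:br1}
[Z,\bar Z]_b=\nu((0,b])\quad\text{for all }b .
\end{equation}
This function has no jumps, so $Z$ has continuous paths.

We next treat $[Z,Z]$. Its increments are bounded in modulus by those of \eqref{eq:br1}. Hence
\[
[Z,Z]_b=\int_{(0,b]}\rho_\omega\,\nu(\dd\omega)
\]
for some jointly measurable random variables $\rho_\omega$ with $|\rho_\omega|\le1$. Summing \eqref{eq:almost} over partitions of $(a,b]$ and using Fatou's lemma gives
\[
\E\biggl|\int_{(a,b]}\bigl(\rho_\omega\circ T-e^{2ib}\rho_\omega\bigr)\,\nu(\dd\omega)\biggr|\le2(b-a)\,\nu((a,b]).
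\]
Sum this bound in turn over ever finer partitions of an arbitrary interval. It follows that the $\nu$-integral of $\rho_\omega\circ T-e^{2i\omega}\rho_\omega$ over that interval vanishes almost surely. Using intervals with rational endpoints and Fubini's theorem, we conclude that
\[
U\rho_\omega=e^{2i\omega}\rho_\omega\quad\text{for $\nu$-almost every }\omega .
\]
A unitary operator on a separable space has at most countably many eigenvalues, and $\nu$ has no atoms. So $\rho_\omega=0$ for $\nu$-almost every $\omega$, that is,
\begin{equation}\label{eq:br2}
[Z,Z]=0 .
\end{equation}

By \eqref{eq:br1} and \eqref{eq:br2}, $\operatorname{Re}Z$ and $\operatorname{Im}Z$ are continuous martingales, each with quadratic variation $\nu((0,b])/2$, and their covariation is zero. We finish as in L\'evy's characterization of Brownian motion. By It\^o's formula, for every $\zeta\in\mathbb C$,
\[
\exp\Bigl(i\operatorname{Re}\bigl(\zeta Z(b)\bigr)+\tfrac14|\zeta|^2\nu((0,b])\Bigr)
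\]
is a bounded martingale. Thus $Z(b)-Z(a)$ is a centered Gaussian that is independent of $\F_a$. By successive conditioning, the whole family $\{Z(b)-Z(a)\}_{b\ge a}$ is jointly Gaussian and independent of $\F_a$. The theorem follows, because
\[
G_n^{(a,\pi]}=2\operatorname{Re}\int_{(a,\pi]}e^{in\omega}\dd Z(\omega)
\]
and $G=G^{(0,\pi]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
We prove \eqref{eq:formulaY}, writing $M=M_{X|Y}$. We use only partitions whose interior points are not atoms of $\sigma_X$. For such a partition let $\sP_k=\sP_{B_k}$, and let $d_k$ be its rank. The ranges of the $\sP_k$ decompose $\mathbb R^n$ orthogonally, and entropies of projected vectors are computed in these ranges.

\medskip\noindent\emph{The upper bound.}
Fix $\cP$, and let $\sigma_\cP$ be the spectral measure of $Q_\cP X$. Let $e_k$ be the least mean-square error in estimating $\sP_k\bv X$ from $Y$ and $\sP_1\bv X,\dots,\sP_{k-1}\bv X$. For fixed $Y$, subtracting these estimates from $\bv X$ is a triangular map that preserves Lebesgue measure, and hence entropy. The Gaussian maximum-entropy bound then gives
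\begin{equation}\label{eq:up1}
h(\bv X|Y)\le\sum_k\frac{d_k}{2}\log\frac{2\pi e\,e_k}{d_k}.
\end{equation}
We claim that
\begin{equation}\label{eq:up2}
\varlimsup_{n\to\infty}e_k/n\le\sigma_\cP(B_k).
\end{equation}
To see this, put $L=\sum_{j<k}X^{B_j}$ and $D=\E_{\omega_{k-1}}X^{B_k}$. Given $\delta>0$, choose an integer $\ell$ and a bounded Lipschitz function $F$ with
\[
\|D_0-F(L_{-\ell}^{\ell},Y_{-\ell}^{\ell})\|\le\delta .
\]
The estimator knows $\hat{\bv L}=\sum_{j<k}\sP_j\bv X$, and $\E|\hat{\bv L}-\bv L|^2=o(n)$ by Lemma~\ref{lem:dft}. Put $\hat D_i=F(\hat L_{i-\ell}^{i+\ell},Y_{i-\ell}^{i+\ell})$ for $\ell<i\le n-\ell$, and $\hat D_i=0$ otherwise. Then $\|\hat{\bv D}-\bv D\|\le\sqrt n\,(\delta+o(1))$. Using Lemma~\ref{lem:dft} once more,
\[
\sqrt{e_k}\le\|\sP_k\bv X-\hat{\bv D}\|\le\sqrt n\,\bigl(\|X_0^{B_k}-D_0\|+\delta+o(1)\bigr).
\]
Since $\|X_0^{B_k}-D_0\|^2=\sigma_\cP(B_k)$, this proves \eqref{eq:up2}.

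Combining \eqref{eq:up1} and \eqref{eq:up2},
\begin{equation}\label{eq:up3}
h(X|Y)\le\frac12\sum_km(B_k)\log\Bigl(2\pi e\,\frac{\sigma_\cP(B_k)}{m(B_k)}\Bigr).
\end{equation}
Take nested partitions $\cP_1,\cP_2,\dots$ with vanishing mesh, and let $M_j$ be the spectral density of $Q_{\cP_j}X$. For $i\ge j$, apply \eqref{eq:up3} to $\cP_i$ and use $\sigma_{\cP_i}\le\sigma_{\cP_j}$. As $i\to\infty$, the step functions that equal $\sigma_{\cP_j}(B)/m(B)$ on each cell $B$ of $\cP_i$ converge a.e.\ to $M_j$, by Lebesgue's differentiation theorem. They are bounded in $L^1(m)$, so the positive parts of their logarithms are uniformly integrable. Fatou's lemma gives
\[
h(X|Y)\le\frac12\int\log(2\pi e\,M_j)\dd m .
\]
Since $M_j\downarrow M$, the upper bound follows by monotone convergence.

\medskip\noindent\emph{The lower bound.}
Fix $\eps,\delta>0$. On a product extension of the space, let $W$ be IID standard Gaussian and independent of $(X,Y)$. Choose a finite set $\Lambda_0\subseteq\Lambda$ with $\sigma_X(\Lambda\setminus\Lambda_0)<\delta$. Choose $\cP$ so fine that
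\[
\|Q_\cP X_0^{\mathrm c}-G_0\|^2<\delta\qquad\text{and}\qquad m(J)<\delta,
\]
where $J$ is the union of the cells that meet $\Lambda_0$. With $R=Q_\cP X-G$ we then have
\begin{equation}\label{eq:dec}
X^{B_k}=\E_{\omega_{k-1}}X^{B_k}+G^{B_k}+R^{B_k},\qquad \sigma_R([0,\pi]\setminus J)<2\delta .
\end{equation}
Let $\Gamma=G-G^J$. By Theorem~\ref{thm:gauss} it is Gaussian. Its spectral density is $M$ off $J$ and zero on $J$. Define
\[
\bv A_k=\sP_k(\bv X^{B_k}+\eps\bv W),\qquad \bv C_k=\sP_k(\boldsymbol\Gamma^{B_k}+\eps\bv W).
\]
By Lemma~\ref{lem:dft}, applied to each $X^{B_k}$ and each $\Gamma^{B_k}$, and by Lemma~\ref{lem:smooth},
\begin{align}
h(\bv X+\eps\bv W|Y)&=h\Bigl(\sum_k\bv A_k\Big|Y\Bigr)+o(n),\label{eq:lo1}\\
h(\boldsymbol\Gamma+\eps\bv W)&=h\Bigl(\sum_k\bv C_k\Bigr)+o(n)\le\sum_kh(\bv C_k)+o(n).\label{eq:lo2}
\end{align}
All these entropies are finite, because of the noise.

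The process $Y$ and the vectors $\bv A_1,\dots,\bv A_{k-1}$ are determined by $\F_{\omega_{k-1}}$ and by $\sP_1\bv W,\dots,\sP_{k-1}\bv W$. The latter are independent of $(X,Y,\sP_k\bv W)$. The chain rule thus gives
\begin{equation}\label{eq:lo3}
h\Bigl(\sum_k\bv A_k\Big|Y\Bigr)\ge\sum_kh(\bv A_k|\F_{\omega_{k-1}}).
\end{equation}
With $\Delta_k=n\,\sigma_R(B_k\setminus J)$, we next show that
\begin{equation}\label{eq:lo4}
h(\bv A_k|\F_{\omega_{k-1}})\ge h(\bv C_k)-\frac{\sqrt{d_k\Delta_k}}{\eps}-\frac{\Delta_k}{2\eps^2}.
\end{equation}
If $B_k\subseteq J$, then $\bv C_k=\eps\sP_k\bv W$, and \eqref{eq:lo4} follows by conditioning on $X$ as well. Otherwise we use \eqref{eq:dec}. Its first term is $\F_{\omega_{k-1}}$-measurable and does not affect the conditional entropy. By Lemma~\ref{lem:smooth}, its third term can be dropped at the cost shown in \eqref{eq:lo4}. What remains is $\bv C_k$, which is independent of $\F_{\omega_{k-1}}$ by Theorem~\ref{thm:gauss}. This proves \eqref{eq:lo4}.

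Now $\sum_kd_k=n$ and $\sum_k\Delta_k\le2n\delta$, so $\sum_k\sqrt{d_k\Delta_k}\le n\sqrt{2\delta}$, however many cells there are. Combining \eqref{eq:lo1}--\eqref{eq:lo4} and letting $n\to\infty$ yields
\[
h(X+\eps W|Y)\ge h(\Gamma+\eps W)-\frac{\sqrt{2\delta}}{\eps}-\frac{\delta}{\eps^2}.
\]
By the Gaussian formula \eqref{eq:KS2},
\[
h(\Gamma+\eps W)=\frac12\int\log\bigl(2\pi e(M+\eps^2)\bigr)\dd m-\frac12\int_J\log\Bigl(1+\frac M{\eps^2}\Bigr)\dd m .
\]
The last integral tends to zero with $\delta$. Using the conditional form of \eqref{eq:rate}, we obtain for every $n$
\[
\frac1nh(\bv X+\eps\bv W|Y)\ge h(X+\eps W|Y)\ge\frac12\int\log(2\pi e\,M)\dd m .
\]
Let $\eps\downarrow0$, using Part~2 of Lemma~\ref{lem:smooth}, and then let $n\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:chirp}}\label{sec:chirp}

\begin{proof}[Proof of Theorem~\ref{thm:chirp}]
We may assume that $X$ is centered. Let $V=H(U)X$ with $|H|\equiv1$. For every $a$, each of $V^{[0,a]}$ and $X^{[0,a]}$ is a filtered version of the other, so they generate the same $\sigma$-field. Hence $M_V=M_X$, and Theorem~\ref{thm:formula} gives $N(V)=N(X)$. The chain rule and the Gaussian maximum-entropy bound give $N(V)\le\mmse(V)$. To prove \eqref{eq:pred} it therefore suffices to show that
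\begin{equation}\label{eq:goal}
\varlimsup_{\tau\to\infty}\mmse\bigl(H_\tau(U)X\bigr)\le\exp\int\log M_X\dd m .
\end{equation}

Partition $[0,\pi]$ into $K=2^r\ge4$ cells of equal length, and put
\[
D=\sum_{k=3}^{K-1}\E_{\omega_{k-2}}X^{B_k},\qquad R=X-D .
\]
Here each band is predicted across a gap of one cell, so Lemma~\ref{lem:chirp} applies to every summand of $D$. Let $V$, $D'$, $R'$ be the images of $X$, $D$, $R$ under $H_\tau(U)$. For any real numbers $c_1,\dots,c_s$,
\[
V_0=\Bigl(R_0'-\sum_{j=1}^sc_jR'_{-j}\Bigr)+\Bigl(D_0'+\sum_{j=1}^sc_j(V_{-j}-D'_{-j})\Bigr).
\]
The norm of the first bracket is $\|R_0-\sum_jc_jR_{-j}\|$, because $H_\tau(U)$ is unitary. By Lemma~\ref{lem:chirp}, the second bracket is within $o(1)$ in $L^2$ of a function of $V_{-1},V_{-2},\dots$. Let $\tau\to\infty$, optimize over $s$ and the $c_j$, and use \eqref{eq:KS1}. This gives
\[
\varlimsup_{\tau\to\infty}\mmse(V)\le\lmmse(R)=\exp\int\log S_R\dd m .
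\]
The density $S_R$ equals $S_{\omega_{k-2}}$ on $B_k$ for $3\le k\le K-1$, and it equals $S_X$ on the other three cells. As $r\to\infty$ it decreases a.e.\ to $M_X$. Monotone convergence proves \eqref{eq:goal}.

If $N(X)>0$, then $h(V)$ is finite and equals $h(V_0|V_{-1},V_{-2},\dots)$, because $I(V_0;V_{-n}^{-1})$ increases to $I(V_0;V_{-\infty}^{-1})$. The expectation in \eqref{eq:condgauss} is therefore
\[
\frac12\log\bigl(2\pi N(X)\bigr)+\frac{\mmse(V)}{2N(X)}-h(V)=\frac12\Bigl(\frac{\mmse(V)}{N(X)}-1\Bigr),
\]
which tends to zero by \eqref{eq:pred}.
\end{proof}

\section{Proofs of Proposition~\ref{prop:calc} and the Corollaries}\label{sec:cons}

\begin{proof}[Proof of Proposition~\ref{prop:calc}]
In Part~1, the processes $X^{[0,a]}$ and $g(U)X^{[0,a]}$ have the same closed linear span, and hence generate the same $\sigma$-field $\F_a$. The error $(I-\E_a)g(U)X=g(U)(I-\E_a)X$ has spectral density $|g|^2S_a$. Now use \eqref{eq:M}.

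In Part~2, let primes refer to $X'$. The process $(X+X')^{[0,a]}$ is measurable with respect to $\F_a\vee\F_a'$, and conditioning on this larger invariant $\sigma$-field can only reduce the spectral density of the error. By independence,
\[
X+X'-\E[X+X'|\F_a\vee\F_a']=(X-\E_aX)+(X'-\E'_aX').
\]
The two terms are independent and centered, so their sum has spectral density $S_a+S_a'$. Take the infimum in \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:water}]
Part~1 is the difference of \eqref{eq:formula} and \eqref{eq:formulaY}.

A Gaussian process $\Gamma$ with spectral measure $\Phi\dd m$ is mixing. If it is independent of $X$, the two are thus jointly ergodic. Since $M_\Gamma=\Phi$, Theorem~\ref{thm:formula} and \eqref{eq:super} give
\begin{equation}\label{eq:addG}
h(X+\Gamma)\ge\frac12\int\log\bigl(2\pi e(M_X+\Phi)\bigr)\dd m .
\end{equation}
Subtracting $h(X)$ proves Part~2.

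For Part~3 take $\Phi=(\theta-M_X)^+$. Let $\hat{\bv X}$ meet the distortion constraint, and take $\Gamma$ independent of $(X,\hat{\bv X})$. Since $\min\{M_X,\theta\}+\Phi=\theta$, we have $\E|\bv X+\boldsymbol\Gamma-\hat{\bv X}|^2\le n\theta$. By data processing, \eqref{eq:rate}, and \eqref{eq:addG},
\[
I(\bv X;\hat{\bv X})\ge I(\bv X+\boldsymbol\Gamma;\hat{\bv X})\ge n\,h(X+\Gamma)-\frac n2\log(2\pi e\theta)\ge\frac n2\int\log^+\frac{M_X}\theta\dd m .
\]
If $X$ takes finitely many values then $R_X$ is bounded, and letting $\theta\downarrow0$ forces $M_X=0$ a.e.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:burg}]
Let $G$ be the spectral innovation of $X$ without side information. Put $\tilde G=G^B$, where $B$ is the complement of an $m$-null set that carries the singular part of $\sigma_G$. By Theorem~\ref{thm:gauss}, $\tilde G$ is Gaussian, and by Proposition~\ref{prop:G}, $\sigma_X=M_X\dd m+\sigma_A$.

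The function $1/S^\star$ is a cosine polynomial of degree at most $p$. So \eqref{eq:burg} implies
\[
\int\frac{M_X}{S^\star}\dd m+\int\frac{\dd\sigma_A}{S^\star}=\int\frac{\dd\sigma_X}{S^\star}=\int\frac{S^\star}{S^\star}\dd m=1 .
\]
By Theorem~\ref{thm:formula}, $2(h^\star-h(X))=-\int\log(M_X/S^\star)\dd m$. Together these give \eqref{eq:deficit}. Both of its terms are nonnegative, and $h_\alpha(X)\le h(X)$ for $\alpha>1$ \cite{BL}. The last assertion follows.
\end{proof}

\section{Discussion}

\subsection{On Theorems~\ref{thm:gauss} and~\ref{thm:formula}}

A white process need not have a flat innovation spectrum. Let $W$ be IID standard Gaussian, let $\Theta$ be an independent fair bit, and let $X_n=\sqrt{s_{n+\Theta}}\,W_n$, where $s_n$ alternates between distinct positive values $s_0$ and $s_1$. Given $\Theta$, the process is Gaussian, and the frequency $\omega$ is correlated only with $\pi-\omega$. Below $\pi/2$ nothing can be predicted. Once the known band passes $\pi/2$, it reveals $\Theta$, and each new frequency can be estimated from its mirror image. Thus $M_X$ is the arithmetic mean of $s_0,s_1$ below $\pi/2$ and their harmonic mean above it. Formula \eqref{eq:formula} returns the correct value $N(X)=\sqrt{s_0s_1}$.

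Ergodicity cannot be dropped. If $X_n=\xi W_n$, where $\xi$ is independent of $W$ and uniform on $\{1,2\}$, then the construction yields $G=X$, which is not Gaussian. Moreover $M_X=5/2$, whereas $N(X)=2$.

The function $M_X$ depends on the whole law of $X$, and we do not claim that it is easy to evaluate. Its advantage over the single number $N(X)$ is that it obeys Proposition~\ref{prop:calc} frequency by frequency.

\subsection{On Theorem~\ref{thm:chirp}}

Let $\xi$ be IID, centered, and of unit variance. Let $X=g(U)\xi$ be a two-sided moving average with $\log|g|$ integrable. Kanter's bound \cite{Kanter,SSW} states that
\[
\mmse(X)\ge N(\xi)\,\lmmse(X).
\]
Its right side equals $N(X)$. Theorem~\ref{thm:chirp} thus shows that the constant $N(\xi)$ is best possible for every law of $\xi_0$ and every amplitude response $|g|$: it is approached by the filters $gH_\tau$. The proof gives no rate of convergence in $\tau$.

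\appendix
\section{Proof of Lemma~\ref{lem:chirp}}\label{app:chirp}

Fix $\delta>0$ and numbers $a<c_1<c_2<c_3<c_4<b$. The variable $D_0$ can be approximated in $L^2$ by a bounded Lipschitz function of finitely many samples of $X^{[0,a]}$. Since $X$ is centered and ergodic, $\sigma_X$ has no atom at zero. So $X^{[0,a]}$ can in turn be approximated by $L=\psi(U)X$, where $\psi$ is smooth, real, even, and compactly supported in $\{0<|\omega|<c_1\}$. We can therefore choose $\ell$, $\psi$, and a bounded Lipschitz $F$ such that the process $A_n=F(L_{n-\ell}^{n+\ell})$ satisfies $\|D_0-A_0\|\le\delta$.

Let $\chi$ be smooth, even, and compactly supported in $\{c_4<|\omega|<\pi\}$, with $0\le\chi\le1$ and $\chi=1$ on $[b,b']$. Then $\chi(U)D=D$, so
\begin{equation}\label{eq:a1}
\|H_\tau(U)D_j-(\chi H_\tau)(U)A_j\|\le\delta .
\end{equation}
Moreover,
\[
(\chi H_\tau)(U)A_j=\sum_ng_nA_{j-n},\qquad L_t=\sum_nf_nV_{t+n},
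\]
where
\[
g_n=\frac1{2\pi}\int_{-\pi}^{\pi}\chi\,H_\tau\,e^{in\omega}\dd\omega,\qquad
f_n=\frac1{2\pi}\int_{-\pi}^{\pi}\psi\,\overline{H_\tau}\,e^{-in\omega}\dd\omega .
\]
Up to sign, both integrals have the phase $n\omega-\tau\omega|\omega|/2$. It is smooth on the supports of $\chi$ and $\psi$, and its derivative is $n-\tau|\omega|$. For some $\kappa>0$, this derivative has modulus at least $\kappa(\tau+|n|)$ on the support of $\chi$ when $n\le c_3\tau$ or $n\ge2\pi\tau$, and on the support of $\psi$ when $n\ge c_2\tau$. The second derivative has modulus $\tau$, and the higher ones vanish. Four integrations by parts show that the corresponding coefficients are $O((\tau+|n|)^{-4})$. Since also $|g_n|\le1$,
\begin{equation}\label{eq:a2}
\sum_{n\le c_3\tau}|g_n|=O(\tau^{-3}),\qquad\sum_{n\ge c_2\tau}|f_n|=O(\tau^{-3}),\qquad\sum_n|g_n|=O(\tau).
\end{equation}

Define $\hat L_t=\sum_{n<c_2\tau}f_nV_{t+n}$ and $\hat A_t=F(\hat L_{t-\ell}^{t+\ell})$. By \eqref{eq:a2} and the Lipschitz property, $\|\hat A_t-A_t\|=O(\tau^{-3})$ uniformly in $t$. Hence
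\begin{equation}\label{eq:a3}
\Bigl\|\sum_ng_nA_{j-n}-\sum_{n>c_3\tau}g_n\hat A_{j-n}\Bigr\|=O(\tau^{-2}).
\end{equation}
The last sum depends only on the samples of $V$ at times before $j+\ell-(c_3-c_2)\tau$, which is negative for large $\tau$. By \eqref{eq:a1} and \eqref{eq:a3}, the distance in the lemma has limit superior at most $\delta$. As $\delta$ is arbitrary, the lemma follows. \qed

\end{document}
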